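\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ii{\mathbf{i}}
\def\jj{\mathbf{j}}
\def\RR{\mathbb{R}}
\def\Yo{Y^\circ}
\def\Lk{\operatorname{Lk}}
\def\Cone{\operatorname{Cone}}

\title[Positive monoids for arbitrary Coxeter groups]
{Positive monoids and regular cell complexes\\ for arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
S.~Fomin and M.~Shapiro proposed to realize the Bruhat intervals of a
Weyl group by links in Lusztig's totally nonnegative monoid, and hoped
for an extension to other Coxeter groups.

We construct an analogue of this monoid for every Coxeter group,
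crystallographic or not; its generators fold paths in affine walls.
We prove that all links, both in the new monoids and in the classical
ones, are regular cell complexes whose closed cells are
\emph{semialgebraically} homeomorphic to balls. The proof uses neither
shellability nor the Poincar\'e conjecture. The method also settles
the two conjectures of Davis, Hersh and Miller on the fibers of
Lusztig's product maps.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

A.~Bj\"orner~\cite{Bj} deduced from shellability~\cite{BW} that every
Bruhat interval in every Coxeter group $W$ is the face poset of a
regular cell complex, and he asked for a natural geometric source of
these complexes. For the Weyl group of a semisimple group, S.~Fomin
and M.~Shapiro~\cite{FS} proposed the links of Bruhat cells in the
totally nonnegative part of a maximal unipotent subgroup. In type~$A$,
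they proved that the strata of these links are contractible and
obtained a product decomposition along each cell. They conjectured
that this holds in all types and that the links are regular cell
complexes \cite[Conjectures~1.9 and~1.10]{FS}. They also raised the
problem of extending the construction and these statements to wider
classes of Coxeter groups.

P.~Hersh~\cite{He} proved the regularity of the link of the identity.
P.~Galashin, S.~Karp and T.~Lam~\cite{GKL} proved regularity and
product decompositions for totally nonnegative flag varieties and
their links, and H.~Bao and X.~He~\cite{BH} treated symmetrizable
Kac--Moody groups. These works settle the conjectures in their
topological form. All of them need an ambient Lie or Kac--Moody group,
so the entries $m_{ij}$, $i\ne j$, of the Coxeter matrix must lie in
$\{2,3,4,6,\infty\}$. For general~$W$, Y.~Gao and T.~Gui~\cite{GG}
recently realized by polytopes those intervals that are lattices.

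In this paper, we remove the restriction on~$W$, for all intervals.
We also strengthen the conclusion, already in type~$A$, from
topological to semialgebraic regularity. The difference is real: by
the double suspension theorem, a semialgebraic set can be homeomorphic
to a ball without being semialgebraically homeomorphic to one.

\medskip

Let $W$ be a Coxeter group with generators $s_i$, $i\in I$,
identity~$e$, length function~$\ell$ and Bruhat order~$\le$. Every
interval lies in a parabolic subgroup of finite rank, so we take $I$
finite. Given elements $x_i(t)$, $t\ge0$, of a monoid and a word
$\ii=(i_1,\dots,i_d)$, we write
\[
x_\ii(t_1,\dots,t_d)=x_{i_1}(t_1)\cdots x_{i_d}(t_d).
\]
The following definition lists everything we need from total positivity.

\begin{definition}
\label{def:monoid}
Let $a\oplus b$ stand for either $a+b$ or $\max(a,b)$. A
\emph{Lusztig monoid} of type~$W$ is a monoid $Y$ generated by
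elements $x_i(t)$, $i\in I$, $t\ge0$, with the following properties.
\begin{itemize}
\item[(L1)] $x_i(0)=1$ and $x_i(a)x_i(b)=x_i(a\oplus b)$.
\item[(L2)] If $\ii$ is a reduced word for~$w$, then $x_\ii$ is
injective on $\RR_{>0}^{\ell(w)}$, and the set
$\Yo_w=x_\ii(\RR_{>0}^{\ell(w)})$ depends only on~$w$. The sets
$\Yo_w$ are pairwise disjoint.
\item[(L3)] Each set $Y_w=\bigcup_{z\le w}\Yo_z$ is identified with a
closed semialgebraic subset of a Euclidean space, in such a way that
every map $x_\ii$ sending $\RR_{\ge0}^d$ into $Y_w$ is continuous,
semialgebraic and proper.
\end{itemize}
\end{definition}

The \emph{classical} examples are the monoids of G.~Lusztig
\cite{Lu,Lu2}, generated by the elements $x_i(t)=\exp(te_i)$ of a
split real semisimple or Kac--Moody group (see
Proposition~\ref{prop:classical}).

Here is a construction that works for any~$W$. Let $V$ be a real
vector space, let $(\alpha_i)_{i\in I}$ be a basis of~$V^*$, and
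define $\alpha_i^\vee\in V$ by
$\alpha_j(\alpha_i^\vee)=-2\cos(\pi/m_{ij})$. The group $W$ acts
on~$V$ by $s_i\lambda=\lambda-\alpha_i(\lambda)\alpha_i^\vee$.
A \emph{path} is a continuous map $\eta:[0,\infty)\to V$ with
$\eta(0)=0$. For $c\in[0,\infty]$, define an operator $T_i^c$ on paths by
\begin{equation}
\label{eq:T}
T_i^c\eta(\tau)=\eta(\tau)+
\max\Bigl(0,\,-c-\min_{0\le\sigma\le\tau}\alpha_i(\eta(\sigma))\Bigr)\,
\alpha_i^\vee .
\end{equation}
It folds the path back each time the path is about to cross the wall
$\alpha_i=-c$. The operator $T_i^\infty$ is the identity, while
$T_i^0$ is the Pitman transform of P.~Biane, P.~Bougerol and
N.~O'Connell~\cite{BBO1,BBO2}.

\begin{theorem}
\label{th:existence}
For every Coxeter group~$W$, the operators $x_i(t)=T_i^{1/t}$,
$t\ge0$, generate a Lusztig monoid of type~$W$, with $\oplus=\max$.
\end{theorem}

We call it the \emph{path monoid} of~$W$. Let $\rho\in V$ be given by
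$\alpha_i(\rho)=1$ for all~$i$. We will see that an element of the
path monoid is determined by its effect on the ray
$\eta_0(\tau)=-\tau\rho$.

\subsection*{Example: $W$ of rank $2$}
For $m_{12}=3$, a direct computation gives
\begin{align*}
T_1^aT_2^bT_1^c\eta_0(\tau)=-\tau\rho
&+\max(0,\,\tau-m,\,2\tau-a-b)\,\alpha_1^\vee\\
&+\max(0,\,\tau-b,\,2\tau-b-c)\,\alpha_2^\vee ,
\end{align*}
where $m=\min(a,c)$. The numbers $m$, $a+b$, $b$, $b+c$ are the
tropicalizations of the four minors $x_{12}$, $x_{13}$, $x_{23}$,
$x_{12}x_{23}-x_{13}$ that cut out the classical monoid in
$SL(3,\RR)$. Accordingly,
$T_1^aT_2^bT_1^c=T_2^{b+c-m}\,T_1^{m}\,T_2^{a+b-m}$,
which is Lusztig's tropical braid relation (cf.~\cite{Lu2}). For
arbitrary $m_{12}$, put $\kappa=2\cos(\pi/m_{12})$. Then
\[
T_1^aT_2^b\eta_0(\tau)=-\tau\rho
+\max(0,\,\tau-a,\,(1+\kappa)\tau-a-\kappa b)\,\alpha_1^\vee
+\max(0,\,\tau-b)\,\alpha_2^\vee .
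\]
For $m_{12}=5$, the tropical monomial $a+\kappa b$ has an irrational
exponent.

\medskip

From now on, an \emph{isomorphism} (written $\cong$) is a
semialgebraic homeomorphism, required to preserve the labels of strata
when there are any. A \emph{ball}, \emph{sphere} or \emph{arc} is a
semialgebraic set isomorphic to a standard closed one.
A \emph{semialgebraic regular cell complex} with face poset $P$ is a
semialgebraic set partitioned into finitely many sets $X_p$, $p\in P$,
such that each $\bigcup_{q\le p}X_q$ is a ball with interior~$X_p$.

Let $Y$ be a Lusztig monoid, and let $u<v$. A \emph{link} of $\Yo_u$
in $Y_v$ is a compact semialgebraic set~$L$, partitioned into strata
$S_w$, $w\in(u,v]$, such that $\RR^{\ell(u)}\times\Cone(L)$ is
isomorphic to an open subset of~$Y_v$. Here $\Cone$ denotes the open
cone, with the apex labelled by~$u$. For a semisimple group, the space
defined in~\cite{FS} is a link in this sense. Indeed, the
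trivialization in \cite[Corollary~4.3]{FS} is given by rational maps,
and its fiber is locally the cone over its intersection with a small
sphere.

\begin{theorem}
\label{th:regular}
Let $Y$ be a Lusztig monoid of any type~$W$, and let $u<v$. A link
$\Lk(u,v)$ of $\Yo_u$ in $Y_v$ exists and is unique up to isomorphism.
It is a semialgebraic regular cell complex with face poset $(u,v]$,
and the cell $S_w$ has dimension $\ell(w)-\ell(u)-1$.
\end{theorem}

\begin{theorem}
\label{th:product}
Under the same assumptions, the stratified space
$Y_{[u,v]}=\bigcup_{w\in[u,v]}\Yo_w$ is isomorphic to
$\Yo_u\times\Cone(\Lk(u,v))$.
\end{theorem}

By Theorem~\ref{th:existence}, these results apply to every interval
of every Coxeter group. Since no shelling is involved, we obtain a
geometric proof of the following known statement, and with it of
Verma's formula for the M\"obius function, in full generality.

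\begin{corollary}[\cite{BW,Bj}]
The order complex of an open Bruhat interval $(u,v)$ is a sphere of
dimension $\ell(v)-\ell(u)-2$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:order} below, it is isomorphic to the boundary of
the ball $\Lk(u,v)$ in the path monoid.
\end{proof}

Our last theorem proves Conjectures~C and~D of J.~Davis, P.~Hersh and
E.~Miller~\cite{DHM}. They showed that the strata below are cells, and
identified the face poset with that of the interior dual block complex
of a subword complex.

\begin{theorem}
\label{th:fibers}
In any Lusztig monoid and for any word~$\ii$, every nonempty fiber of
$x_\ii:\RR_{\ge0}^d\to Y$ is contractible. If $Y$ is the classical
monoid of a semisimple group, then the fiber, stratified by the faces
of~$\RR_{\ge0}^d$, is a semialgebraic regular cell complex.
\end{theorem}

\begin{remark}
Our isomorphisms are not claimed to be smooth on strata, unlike those
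in \cite[Theorem~1.7]{FS}. For a Weyl group, the path monoid and the
classical monoid are different monoids, although the stratified
spaces $Y_v$ are isomorphic (Corollary~\ref{cor:cone}). We do not know
whether a Lusztig monoid with $\oplus=+$ exists in types $H_3$
and~$H_4$.
\end{remark}

Several ideas used below come from earlier work. Collapsing families
of curves in the boundary of a ball is the method of~\cite{He}.
N.~Reading's zipping construction~\cite{Re} is a combinatorial
counterpart of our induction, and Lemma~\ref{lem:arcs} is a
semialgebraic relative of M.~Cohen's theorem on simplicial maps with
collapsible fibers~\cite{Co}. Cell-like maps were used in total
positivity in \cite{DHM,BH2}. The path monoid rests on the braid
relations for Pitman transforms~\cite{BBO1}. Its generators are
tropical versions of path transformations studied in \cite{BBO2,Ch},
and the monotone paths of Section~\ref{sec:paths} are
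Lakshmibai--Seshadri paths~\cite{Li} without the integrality
conditions.

Section~\ref{sec:prelim} collects background material and first
consequences of the axioms. Section~\ref{sec:paths} derives
Theorem~\ref{th:existence} from a braid relation
(Lemma~\ref{lem:braid}), whose proof is postponed to
Section~\ref{sec:braid}. Theorem~\ref{th:regular} is proved in
Section~\ref{sec:links}, and Theorems~\ref{th:product}
and~\ref{th:fibers} in Section~\ref{sec:product}.

\section{Preliminaries}
\label{sec:prelim}

We refer to~\cite{BB} for Coxeter groups. The number $\alpha_i(w\rho)$
is positive if $s_iw>w$ and negative otherwise; in particular,
$w\mapsto w\rho$ is injective. Let $s_i*w$ be the larger of $w$
and~$s_iw$. By the lifting property, $w\mapsto s_i*w$ preserves the
Bruhat order. The \emph{Demazure product} of a word is
$\delta(\ii)=s_{i_1}*(\cdots*(s_{i_d}*e))$. One has $z\le\delta(\ii)$
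if and only if some subword of $\ii$ is a reduced word for~$z$
\cite[Lemma~3.4]{KM}.

\begin{proposition}
\label{prop:classical}
Let $G$ be the split real Kac--Moody group of any generalized Cartan
matrix, with Chevalley generators~$e_i$. The elements $\exp(te_i)$,
$t\ge0$, generate a Lusztig monoid, with $\oplus=+$.
\end{proposition}

\begin{proof}
Property (L1) is clear. Property (L2) is due to Lusztig
\cite[\S2]{Lu}, and we recall why it holds in this generality. Let
$B_-$ be the negative Borel subgroup, and let $\ii$ be a reduced word
for~$w$. The set $x_\ii(\RR_{>0}^{\ell(w)})$ lies in $B_-wB_-$, which
gives disjointness. It is unchanged by a braid move, by the finite
type case of rank~$2$. By the Bruhat decomposition (see~\cite{Ku}), the
product $x_\ii(t)$ determines the coset $x_{i_1}(t_1)B_-$, hence
$t_1$, and then all the $t_k$ by induction.

For (L3), let $\xi$ be a lowest weight vector of regular weight in an
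integrable module. The stabilizer of the line $\RR\xi$ is $B_-$, so
$y\mapsto y\xi$ is injective on~$Y$. The map $t\mapsto x_\ii(t)\xi$ is
polynomial, with values in a finite-dimensional subspace. Its
coefficient of $e_i\xi$ is $\sum_{i_k=i}t_k$, so it is proper
on~$\RR_{\ge0}^d$. Taking $\ii$ reduced shows that $Y_w\xi$ is closed
and semialgebraic.
\end{proof}

For semisimple~$G$, this gives the usual semialgebraic structure
on~$Y$, because orbits of unipotent groups are closed.

\begin{lemma}
\label{lem:demazure}
Assume {\rm(L1)} and {\rm(L2)}. Then
$x_i(t)\Yo_w\subset\Yo_{s_i*w}$ for $t>0$. Consequently
$x_\ii(\RR_{>0}^d)\subset\Yo_{\delta(\ii)}$,
$x_\ii(\RR_{\ge0}^d)=Y_{\delta(\ii)}$, and $Y=\bigcup_w\Yo_w$.
\end{lemma}

\begin{proof}
If $s_iw>w$, use (L2). Otherwise choose a reduced word for $w$ that
begins with~$i$, and use (L1). The rest follows from the subword
property of~$\delta$.
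\end{proof}

\begin{lemma}
\label{lem:mu}
Let $Y$ be a Lusztig monoid, and let $w\in W$.
\begin{enumerate}
\item For $z\le w$, the inclusion $Y_z\to Y_w$ is a closed
semialgebraic embedding. Moreover $\Yo_w\cong\RR^{\ell(w)}$.
\item The map
\[
\mu:[0,\infty)\times Y_w\to Y_{s_i*w},\qquad \mu(t,y')=x_i(t)y',
\]
is continuous, semialgebraic, proper and surjective.
\item The fiber of $\mu$ over a point $y\in\Yo_z$ of its image is an
arc contained in $[0,\infty)\times Y_z$ if $s_iz<z\le w$, and is a
point otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ii$ be a reduced word for~$w$. The maps $x_\ii$ and
$\mathrm{id}\times x_\ii$ are proper semialgebraic surjections onto
$Y_w$ and $[0,\infty)\times Y_w$. So a map defined on either space is
continuous, semialgebraic and proper as soon as its composition with
this surjection is. Together with (L3) and Lemma~\ref{lem:demazure},
this proves Part~2 and, applied to~$z$, the first claim of Part~1. The
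second claim holds because $\RR_{>0}^{\ell(w)}$ is the full preimage
of $\Yo_w$ under~$x_\ii$.

Suppose $x_i(t)y'=y$. If $s_iz>z$, then Lemma~\ref{lem:demazure}
forces $t=0$. If $s_iz<z$, it forces $y'\in\Yo_{s_iz}\cup\Yo_z$. In
the latter case $(b,y_0)\mapsto x_i(b)y_0$ is a bijection
$[0,\infty)\times\Yo_{s_iz}\to\Yo_{s_iz}\cup\Yo_z$, by~(L2). Write
$y=x_i(m)y_0$ with $m>0$. By (L1), the solutions are the pairs
$(t,x_i(b)y_0)$ with $t\oplus b=m$. If $z\not\le w$, only $b=0$ is
allowed. If $z\le w$, all of them are allowed, and
$\{(t,b)\in\RR_{\ge0}^2:t\oplus b=m\}$ is an arc for both choices
of~$\oplus$.
\end{proof}

We will need three standard facts from semialgebraic and piecewise
linear (PL) topology.

\smallskip\noindent
(F1) A compact semialgebraic set with a continuous semialgebraic
function $g$ has a semialgebraic triangulation, compatible with
finitely many given semialgebraic subsets, in which $g$ is affine on
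each simplex \cite[Chapter~4]{Cs}. If $g\ge0$, it follows that
$\{g\le\varepsilon\}$ is a regular neighborhood of $g^{-1}(0)$, with
frontier $g^{-1}(\varepsilon)$, for all small $\varepsilon>0$.

\smallskip\noindent
(F2) Near each point, a locally closed semialgebraic set is the cone
over its intersection with a small sphere \cite[\S9.3]{BCR}. Up to
isomorphism, this \emph{link of the point} is invariant under local
isomorphisms~\cite{CK}. Isomorphic compact polyhedra are PL
homeomorphic \cite[Corollary~4.3]{SY}.

\smallskip\noindent
(F3) In a compact PL $n$-manifold, a regular neighborhood of a
collapsible polyhedron is an $n$-ball. A regular neighborhood of the
boundary is a collar, and the closure of its complement is PL
homeomorphic to the manifold. The closure of the complement of a PL
$n$-ball in a PL $n$-sphere is an $n$-ball. The link of a simplex in a
triangulated PL manifold is a ball or a sphere. See
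\cite[Chapters~2--3]{RS}.

\smallskip
By an \emph{$n$-manifold} we mean a locally closed semialgebraic set
in which the link of each point is a sphere or a ball of dimension
$n-1$. Points of the second kind form the boundary. By (F2), every
semialgebraic triangulation of a compact manifold is a PL manifold.

For a finite poset~$P$, let $C(P)$ be the set of vectors
$p\in\RR_{\ge0}^P$ whose support is a chain, and let $|p|$ be the sum
of the coordinates. Then $\Delta(P)=\{p\in C(P):|p|=1\}$ is the order
complex, and $C(P)=\Cone(\Delta(P))$. We label a nonzero vector by the
largest element of its support. We abbreviate $C((u,v])$ to $C(u,v]$,
and so on; the origin of $C(u,v]$ is labelled by~$u$.

\begin{lemma}
\label{lem:order}
A semialgebraic regular cell complex with face poset $P$ is isomorphic
to~$\Delta(P)$.
\end{lemma}

\begin{proof}
Remove a maximal cell~$X_p$. By induction, the rest is isomorphic to
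$\Delta(P\setminus\{p\})$, and the boundary of the cell goes to
$\Delta(P_{<p})$. A ball is the closed cone over its boundary, so the
isomorphism extends by coning.
\end{proof}

\section{Folded paths. Proof of Theorem~\ref{th:existence}}
\label{sec:paths}

We write $r_+=\max(0,r)$ and
$T_\ii^c=T_{i_1}^{c_1}\cdots T_{i_d}^{c_d}$.

\begin{lemma}
\label{lem:idempotent}
$T_i^aT_i^b=T_i^{\min(a,b)}$.
\end{lemma}

\begin{proof}
Let $D(\tau)=-\min_{\sigma\le\tau}\alpha_i(\eta(\sigma))$, so that
$T_i^b\eta=\eta+(D-b)_+\alpha_i^\vee$. As long as $D\le b$, this path
agrees with~$\eta$. Once $D>b$, we have
$\alpha_i(T_i^b\eta)\ge D-2b>-b$. So the counterpart of $D$ for the
path $T_i^b\eta$ is $\min(D,b)$. The lemma now follows from the
identity
\[
(D-b)_++(\min(D,b)-a)_+=(D-\min(a,b))_+ . \qedhere
\]
\end{proof}

Call a path $\eta$ \emph{monotone} if it consists of finitely many
linear pieces and its right derivative is $-w_\eta(\tau)\rho$, where
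$w_\eta:[0,\infty)\to W$ is weakly increasing in the Bruhat order. Let
$w_\eta(\infty)$ be the last value of~$w_\eta$, and put
\[
\theta(\eta)=\inf\{\tau:w_\eta(\tau)\ne e\}.
\]
The ray $\eta_0$ is monotone, and $\theta(\eta_0)=\infty$.

\begin{lemma}
\label{lem:monotone}
Let $\eta$ be monotone, let $0\le c<\infty$, and let $\zeta=T_i^c\eta$.
\begin{enumerate}
\item The path $\zeta$ is monotone, and
$w_\zeta(\infty)=s_i*w_\eta(\infty)$.
\item $\theta(\zeta)=\min(\theta(\eta),c)$.
\item If $s_iw_\eta(\infty)>w_\eta(\infty)$, then $c$ and $\eta$ can
be recovered from $\zeta$ and~$i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\alpha_i\circ\eta$ and
$J(\tau)=\min(-c,\min_{\sigma\le\tau}h(\sigma))$. Then $J\le h$ and
$\zeta=\eta-(c+J)\alpha_i^\vee$. The slope of $h$ is negative where
$s_iw_\eta>w_\eta$, and positive elsewhere. Cut $[0,\infty)$ into
finitely many intervals on which $\eta$ and $J$ are linear. On each of
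them, either $J$ is constant and $w_\zeta=w_\eta$, or $J=h$ is
decreasing. In the second case we call the interval \emph{reflected};
there $\zeta'=s_i\eta'$, and so $w_\zeta=s_iw_\eta=s_i*w_\eta$.

Consider two consecutive intervals, on which $w_\eta$ takes the values
$w\le w'$. Since $w\le s_i*w\le s_i*w'$, monotonicity of $w_\zeta$
could fail only if the first interval is reflected and the second is
not. Then $h=J$ at their common point, and $h\ge J$ with $J$ constant
on the second interval. So $h$ increases there, and
$w'=s_i*w'\ge s_i*w$. Thus $\zeta$ is monotone. The unbounded interval
is reflected exactly when $h$ decreases on it, which completes Part~1.

On $[0,\theta(\eta))$ we have $h(\tau)=-\tau$, so the reflected part
of this interval is the part after time~$c$. Since $w_\zeta\ge w_\eta$
everywhere, Part~2 follows.

In Part~3, $h$ tends to~$-\infty$. For $\sigma\ge\tau$ we have
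\[
\alpha_i(\zeta(\sigma))=h(\sigma)-2J(\sigma)-2c\ge-J(\tau)-2c,
\]
with equality at the first $\sigma\ge\tau$ where $h(\sigma)=J(\tau)$.
Hence $\zeta$ determines the function $J+2c$. Its value at $\tau=0$
is~$c$. So $\zeta$ determines $c$, $J$ and~$\eta$.
\end{proof}

\begin{lemma}
\label{lem:braid}
Let $\ii$ and $\jj$ be reduced words for the same element, of
length~$l$. For every $c\in\RR_{>0}^l$ there is $c'\in\RR_{>0}^l$ such
that $T_\ii^c=T_\jj^{c'}$ as operators on paths.
\end{lemma}

We prove this lemma in Section~\ref{sec:braid}.

\subsection*{Proof of Theorem~\ref{th:existence}}
Property (L1) is Lemma~\ref{lem:idempotent}. By Lemma~\ref{lem:braid},
the set $\Yo_w$ does not depend on the reduced word. If $y\in\Yo_w$
and $\eta=y\eta_0$, then $w_\eta(\infty)=w$ by
Lemma~\ref{lem:monotone}(1). Repeated use of
Lemma~\ref{lem:monotone}(3) recovers from $\eta$ the parameters of $y$
in any reduced word. This proves (L2). In view of
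Lemma~\ref{lem:demazure}, it also shows that $y\mapsto y\eta_0$ is
injective on~$Y$.

To verify (L3) for $Y_v$, $v\ne e$, we use the coordinates
\[
q_z(y)=1/\inf\{\tau:w_{y\eta_0}(\tau)\ge z\},\qquad z\in(e,v],
\]
where $\inf\emptyset=\infty$. They determine the function
$w_{y\eta_0}$, hence~$y$. Suppose that $x_\ii$ takes values in~$Y_v$.
By Lemma~\ref{lem:monotone}(2),
\begin{equation}
\label{eq:proper}
\max_z q_z(x_\ii(t))=\max_k t_k .
\end{equation}
In particular, the $q_z$ are finite. The map $q\circ x_\ii$ is
semialgebraic by \eqref{eq:T} and the Tarski--Seidenberg theorem.

Let $t^{(n)}\to t$ in $\RR_{\ge0}^d$. By \eqref{eq:T}, the paths
$\eta_n=x_\ii(t^{(n)})\eta_0$ converge to $\eta=x_\ii(t)\eta_0$
uniformly on bounded intervals. Every subsequence has a further
subsequence in which all $w_{\eta_n}$ run through the same chain
$e=z_0<\dots<z_m$, and the time of arrival at each $z_k$ converges to
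some $\tau_k\in[0,\infty]$. Passing to the limit, we see that
$w_\eta(\tau)=z_k$ for the largest $k$ with $\tau_k\le\tau$. Therefore
$q_z(x_\ii(t))$ and the limit of $q_z(x_\ii(t^{(n)}))$ along this
subsequence both equal $1/\tau_k$, where $k$ is the least index with
$z_k\ge z$. Both are $0$ if there is no such index.

Thus $q\circ x_\ii$ is continuous, and it is proper
by~\eqref{eq:proper}. Taking for $\ii$ a reduced word for~$v$, we
conclude that $q(Y_v)$ is closed and semialgebraic. \qed

\section{Collapsing arcs. Proof of Theorem~\ref{th:regular}}
\label{sec:links}

The first lemma takes the place of the Poincar\'e conjecture in
\cite{GKL,BH}.

\begin{lemma}
\label{lem:ball}
A compact $n$-manifold $X$ whose interior is isomorphic to $\RR^n$ is
a ball.
\end{lemma}

\begin{proof}
We may assume $n\ge1$. Let $\varphi$ be an isomorphism of the interior
onto~$\RR^n$. The function $g=(1+\|\varphi\|^2)^{-1}$, extended by
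zero to~$\partial X$, is continuous and semialgebraic. By (F1), the
set $\{g\le\varepsilon\}$ is a regular neighborhood of~$\partial X$.
By (F3), $X$ is isomorphic to $\{g\ge\varepsilon\}$, and $\varphi$
maps this set onto a round ball.
\end{proof}

\begin{lemma}
\label{lem:arcs}
Let $M$ be an $n$-ball, $n\ge1$, and let $f:M\to X$ be a continuous
semialgebraic surjection onto a semialgebraic set. Suppose that each
fiber of $f$ is either a point or an arc contained in~$\partial M$.
Then $X$ is an $n$-ball with boundary $f(\partial M)$.
\end{lemma}

\begin{proof}
We use induction on~$n$. For $n=1$, the map is bijective. Let
$n\ge2$. Since $f$ is a closed map, it restricts to an isomorphism of
the interior of $M$ onto the open set $X\setminus f(\partial M)$. By
Lemma~\ref{lem:ball}, it suffices to show that the link of each point
$y\in f(\partial M)$ is an $(n-1)$-ball.

Apply (F1) to $M$, its subset $\partial M$, and the function
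$g=\|f-y\|^2$. The fiber $g^{-1}(0)$ is a point or an arc
in~$\partial M$, so it is collapsible. For small~$\varepsilon$, the
sets $U=\{g\le\varepsilon\}$ and $U\cap\partial M$ are regular
neighborhoods of this fiber in $M$ and in~$\partial M$. Hence they are
balls, of dimensions $n$ and $n-1$. The frontier
$M'=g^{-1}(\varepsilon)$ is the closure of the complement of
$U\cap\partial M$ in the sphere~$\partial U$. By (F3), it is an
$(n-1)$-ball, and $\partial M'=M'\cap\partial M$.

The set $M'$ is a union of fibers of~$f$, so $f:M'\to f(M')$ satisfies
the hypotheses of the lemma. By induction, $f(M')$ is an $(n-1)$-ball.
But $f(M')$ is the intersection of $X$ with a small sphere centered
at~$y$.
\end{proof}

In the rest of this section, $Y$ is an arbitrary Lusztig monoid. For a
closed semialgebraic set $X\subset\RR^N$, let
$\widehat X=X\cup\{\infty\}\subset S^N$ be its one-point
compactification.

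\begin{proposition}
\label{prop:ball}
For $w\ne e$, the space $\widehat Y_w$ is a ball of dimension
$\ell(w)$ with interior~$\Yo_w$.
\end{proposition}

\begin{proof}
Write $w=s_iw'$ with $w'<w$, and let $M$ be the one-point
compactification of $[0,\infty)\times Y_{w'}$. If $w'=e$, then
$Y_{w'}$ is a point. Otherwise, by induction, $Y_{w'}$ is a ball with
one boundary point removed, so it is isomorphic to a closed
half-space. In both cases $[0,\infty)\times Y_{w'}$ is isomorphic to a
closed half-space. Hence $M$ is an $\ell(w)$-ball with interior
$(0,\infty)\times\Yo_{w'}$.

The proper map $\mu$ of Lemma~\ref{lem:mu} extends to a surjection
$M\to\widehat Y_w$, whose fiber over $\infty$ is a point. A fiber that
is not a point is an arc in $[0,\infty)\times Y_z$ with $s_iz<z\le w'$.
Since $s_iw'>w'$, we have $z\ne w'$, so the arc lies in~$\partial M$.
Thus Lemma~\ref{lem:arcs} applies. The interior of $M$ is mapped
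onto~$\Yo_w$ by~(L2).
\end{proof}

\begin{corollary}
\label{cor:cone}
The stratified spaces $Y_v$ and $C(e,v]$ are isomorphic.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:ball}, $\widehat Y_v$ is a semialgebraic
regular cell complex. Its face poset $P$ is $(e,v]$ with two
incomparable elements $e$ and $\infty$ adjoined below it. By
Lemma~\ref{lem:order}, $Y_v$ is isomorphic to $\Delta(P)$ with the
vertex $\infty$ removed. A point of the latter space is a triple
$(p_e,p_\infty,p)$ with $p\in C(e,v]$, $p_ep_\infty=0$,
$p_e+p_\infty+|p|=1$ and $p_\infty<1$. Sending it to
$p/(1-p_\infty)^2$ gives the required isomorphism.
\end{proof}

\subsection*{Proof of Theorem~\ref{th:regular}}
By Corollary~\ref{cor:cone}, $\Delta(e,v]$ is a link for $u=e$. For
$u\ne e$, the open subset $\{p_u>0\}$ of $C(e,v]$ is the product of
the stratum labelled $u$ and $C(u,v]$. This stratum is isomorphic to
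$\RR^{\ell(u)}$, so $\Delta(u,v]$ is a link.

Now let $L$ be any link, let $w\in(u,v]$, and put $k=\ell(u)$ and
$L_w=\bigcup_{u<z\le w}S_z$. Since $Y_w$ is closed in~$Y_v$, the set
$L_w$ is compact. The space $U=\RR^k\times\Cone(L_w)$ is isomorphic to
an open subset of~$Y_w$. By Proposition~\ref{prop:ball}, it is an
$\ell(w)$-manifold with interior $\RR^k\times(0,\infty)\times S_w$.

The point $(0,\text{apex})$ lies in $\partial U$. Its link, the join
of $S^{k-1}$ and $L_w$, is therefore an $(\ell(w)-1)$-ball. If $k=0$,
this join is $L_w$ itself. If $k>0$, then $L_w$ is the link of a
$(k-1)$-simplex in a triangulation of the join, so it is a ball or a
sphere; it is not a sphere, because a join of spheres is a sphere.
Thus $L_w$ is a ball of dimension $\ell(w)-k-1$. Comparing interiors
in $\RR^k\times(0,\infty)\times L_w$, we see that the interior of
$L_w$ is~$S_w$.

So $L$ is a semialgebraic regular cell complex with face poset
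$(u,v]$. By Lemma~\ref{lem:order}, $L\cong\Delta(u,v]$, which proves
uniqueness. \qed

\section{Proofs of Theorems~\ref{th:product} and~\ref{th:fibers}}
\label{sec:product}

We will shrink $Y_{[u,v]}$ onto a product neighborhood of~$\Yo_u$, one
stratum at a time. Let $e<u<w$. Write each $p\in C(e,w)$ as $p_0+p_1$,
where $p_1$ is supported on $[u,w)$ and $p_0$ on its complement. Put
\[
E=\{p\in C(e,w):p_1\ne0\},\qquad
Z=\{(p,a)\in C(e,w)\times[0,\infty):|p_1|+a>0\}.
\]

\begin{lemma}
\label{lem:shrink}
There is an isomorphism $\Theta:Z\to E\times[0,\infty)$ that is the
identity on $E\times\{0\}$.
\end{lemma}

\begin{proof}
Let $n=\ell(w)-1$. It is enough to find an isomorphism of $Z$ with
$\RR^n\times[0,\infty)$ that takes $E\times\{0\}$ onto
$\RR^n\times\{0\}$. With $m=|p_1|+a$, define
\[
\Phi(p,a)=\Bigl(\Bigl(1-\frac{|p_1|}{2m}\Bigr)p_0
+\Bigl(1+\frac{|p_0|}{2m}\Bigr)p_1,\ a\Bigr).
\]
This map rescales $p_0$ and $p_1$ by positive factors, and preserves
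$a$ and $\nu=|p|$. It replaces $r=|p_1|$ by
$r+\frac{r(\nu-r)}{2(r+a)}$. For $a>0$, this is an increasing
bijection of $[0,\nu]$. For $a=0$, it is a bijection
$(0,\nu]\to(\nu/2,\nu]$. So $\Phi$ is a continuous bijection of $Z$
onto
\[
Z'=\{(p,a)\in C(e,w)\times[0,\infty):a>0\text{ or }|p_1|>|p_0|\}.
\]
Under $\Phi$, at most half of the mass $|p_0|$ is moved to~$p_1$.
Hence if $m\to0$ along a sequence in~$Z$, its image has no limit point
in~$Z'$. The same holds if $\nu+a\to\infty$. Thus $\Phi:Z\to Z'$ is
proper, and is an isomorphism.

By Theorem~\ref{th:regular}, $\Delta(e,w)$ is an $(n-1)$-sphere. Its
subset $\{|p_1|\ge1/2\}$ is a regular neighborhood of the full
subcomplex $\Delta[u,w)$, which is a cone with apex~$u$ and so is
collapsible. By (F3), this neighborhood and the closure of its
complement are balls. So the sphere is isomorphic to a round one in
such a way that they become hemispheres. Taking cones, we identify
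$C(e,w)$ with $\RR^n$, and $\{|p_1|>|p_0|\}$ with the half-space
$\{\xi_1>0\}$. Then
\[
Z'\cong\{(\xi,a)\in\RR^n\times[0,\infty):a>0\text{ or }\xi_1>0\}.
\]
In the $(\xi_1,a)$-plane, this condition defines the product of
$(0,\infty)$ and a half-open semicircle, whose endpoint corresponds to
$a=0$. This gives the isomorphism we need.
\end{proof}

\subsection*{Proof of Theorem~\ref{th:product}}
Identify $Y_v$ with $C(e,v]$ and $\Lk(u,v)$ with $\Delta(u,v]$. The
case $u=e$ is then clear, so let $u\ne e$. For a nonempty lower order
ideal $Q$ of $[u,v]$, let $O_Q$ be the set of vectors in $C(e,v]$
whose support meets~$Q$. Then
\[
O_{[u,v]}=Y_{[u,v]},\qquad O_{\{u\}}=\Yo_u\times C(u,v].
\]
So it suffices to prove that $O_Q\cong O_{Q'}$, where
$Q'=Q\setminus\{w\}$ and $w\ne u$ is maximal in~$Q$.

Let $A\subset O_Q$ and $A'\subset O_{Q'}$ consist of the vectors
supported on elements comparable with~$w$. Splitting such a vector
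into its parts below, at and above~$w$, we get
\[
A=Z\times C(w,v],\qquad A'=E\times[0,\infty)\times C(w,v].
\]
Let $A_0$ be the set of vectors in $O_Q$ whose $w$-coordinate
vanishes. Then $O_Q=A\cup A_0$ and $O_{Q'}=A'\cup A_0$ are covers by
closed subsets, and
\[
A\cap A_0=A'\cap A_0=E\times\{0\}\times C(w,v].
\]
Hence $\Theta\times\mathrm{id}$ on $A$ and the identity on $A_0$ glue
to a semialgebraic homeomorphism $O_Q\to O_{Q'}$. It moves only
vectors with a positive $w$-coordinate, keeps this coordinate
positive, and does not change the part above~$w$. Therefore it
preserves labels. \qed

\subsection*{Proof of Theorem~\ref{th:fibers}}
Let $F=x_\ii^{-1}(y)$ be nonempty. For $0\le k\le d$, put
$w_k=\delta(i_{k+1},\dots,i_d)$ and
\[
F_k=\{(t_1,\dots,t_k,y')\in\RR_{\ge0}^k\times Y_{w_k}:
x_{i_1}(t_1)\cdots x_{i_k}(t_k)\,y'=y\}.
\]
Thus $F_d=F$ and $F_0=\{y\}$. Replacing $(t_k,y')$ by $x_{i_k}(t_k)y'$
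defines a map $F_k\to F_{k-1}$. By Lemma~\ref{lem:mu}, it is a
continuous surjection whose fibers are points and arcs. Since $F$ is
compact, all the $F_k$ are compact semialgebraic sets. A surjection of
compact polyhedra whose fibers are points and arcs is cell-like, and a
cell-like map of compact polyhedra is a homotopy
equivalence~\cite{La}. Hence $F$ is contractible.

Now let $Y$ be the classical monoid of a semisimple group, and let
$y\in\Yo_w$. The support of a point of $F$ is a subword $\jj$ with
$\delta(\jj)=w$, and the points supported inside $\jj$ form the fiber
$x_\jj^{-1}(y)$. So we may assume that $\delta(\ii)=w$, and must show
that $F$ is a ball with interior $F\cap\RR_{>0}^d$.

Let $N$ be the maximal unipotent subgroup containing~$Y$. By
\cite[Theorems~1.1 and~1.2]{FZ}, each variety $N^z=N\cap B_-zB_-$ is
smooth, $\Yo_z$ is open in its set of real points, and the
parametrizations in (L2) are diffeomorphisms. Consider the
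multiplication $(0,\infty)\times\Yo_z\to\Yo_{s_i*z}$. If $s_iz>z$, it
is a diffeomorphism. If $s_iz<z$, it is the second component of the
diffeomorphism
\[
(t,\,x_i(b)y_0)\mapsto\Bigl(\frac{t}{t+b},\,x_i(t+b)y_0\Bigr),
\qquad y_0\in\Yo_{s_iz},
\]
onto $(0,1)\times\Yo_z$. By induction on~$d$, there is a semialgebraic
diffeomorphism
\begin{equation}
\label{eq:trivial}
\RR_{>0}^d\cong(0,1)^{d-\ell(w)}\times\Yo_w
\end{equation}
that turns $x_\ii$ into the projection onto~$\Yo_w$.

Let $t\in F$. The polynomial map $x_\ii$ sends all of $\RR^d$ into the
Zariski closure of~$N^w$. Since $N^w$ is locally closed, it sends a
neighborhood of $t$ into~$N^w$. By \eqref{eq:trivial}, applied to the
support of~$t$, the differential at $t$ is already surjective on the
span of the coordinates that are nonzero at~$t$. By the semialgebraic
implicit function theorem \cite[\S2.9]{BCR}, the equation $x_\ii=y$
expresses $\ell(w)$ of these coordinates, near~$t$, in terms of all
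the others. Hence $F$ is a manifold with interior $F\cap\RR_{>0}^d$.
This interior is isomorphic to $(0,1)^{d-\ell(w)}$
by~\eqref{eq:trivial}, so $F$ is a ball by Lemma~\ref{lem:ball}. \qed

\section{Proof of Lemma~\ref{lem:braid}}
\label{sec:braid}

Let $P_i=T_i^0$. Formula \eqref{eq:T} also defines $P_i$ on paths with
a bounded domain $[0,R]$. We use the following theorem.

\begin{theorem}[{\cite[\S2]{BBO1}; see also \cite[\S\S3.3--3.4]{BBO2}}]
\label{th:pitman}
In any Coxeter group, the operator $P_{i_1}\cdots P_{i_l}$ is the same
for all reduced words $(i_1,\dots,i_l)$ of a given element.
\end{theorem}

The idea is to store the parameters $c_1,\dots,c_l$ in an initial
segment of the path. For a path $\gamma$ on $[0,R]$, let
$\gamma\cdot\eta$ be the path that follows $\gamma$ and then takes the
value $\gamma(R)+\eta(\tau)$ at time $R+\tau$. Put
\[
\varphi_i(\gamma)=\alpha_i(\gamma(R))-\min_{[0,R]}\alpha_i\circ\gamma\ \ge0 .
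\]
The minimum of $\alpha_i$ along $\gamma\cdot\eta$ up to time $R+\tau$
equals
\[
\min_{[0,R]}\alpha_i\circ\gamma+
\min\Bigl(0,\ \varphi_i(\gamma)+\min_{[0,\tau]}\alpha_i\circ\eta\Bigr).
\]
This gives a form of the tensor product rule for paths
(cf.~\cite{BBO2}):
\begin{equation}
\label{eq:concat}
P_i(\gamma\cdot\eta)=(P_i\gamma)\cdot\bigl(T_i^{\varphi_i(\gamma)}\eta\bigr).
\end{equation}

\begin{lemma}
\label{lem:prefix}
Let $\ii$ be a reduced word of length~$l$, and let $c\in\RR_{>0}^l$.
For large~$R$, there are paths $\gamma_0,\dots,\gamma_l$ on $[0,R]$
such that $P_{i_k}\gamma_k=\gamma_{k-1}$ and
$\varphi_{i_k}(\gamma_k)=c_k$ for $k=1,\dots,l$.
\end{lemma}

\begin{proof}
Let $z_k=s_{i_k}\cdots s_{i_1}$. We construct the paths in turn,
keeping the following property: for some constant $M_k$ independent
of~$R$, the difference $\gamma_k(\tau)-\tau z_k\rho$ has norm at most
$M_k$, and vanishes for $\tau\le R-M_k$. Start with
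$\gamma_0(\tau)=\tau\rho$.

Given $\gamma_{k-1}$, put $i=i_k$, $h=\alpha_i\circ\gamma_{k-1}$ and
$b=\alpha_i(z_{k-1}\rho)$. Since $\ii$ is reduced, $b>0$. The function
$h(\tau)-b\tau$ is bounded, and vanishes outside an interval of
bounded length ending at~$R$, with bounds independent of~$R$. So
$h\ge0$ and $h(R)\ge c_k$ for large~$R$. Following the inversion
formula in \cite[\S3.1]{BBO2}, we set
\[
K(\tau)=\min\Bigl(h(R)-c_k,\ \min_{[\tau,R]}h\Bigr),\qquad
\gamma_k=\gamma_{k-1}-K\alpha_i^\vee .
\]
Because $b>0$, the function $K(\tau)-b\tau$ is again uniformly
bounded, and vanishes outside an interval of uniformly bounded length
ending at~$R$. As $z_k\rho=z_{k-1}\rho-b\alpha_i^\vee$, the path
$\gamma_k$ has the property stated above.

The function $K$ is weakly increasing, and $0\le K\le h$. For
$\sigma\le\tau$, we get
\[
\alpha_i(\gamma_k(\sigma))=h(\sigma)-2K(\sigma)\ge-K(\tau).
\]
Equality holds at the last $\sigma\le\tau$ with $h(\sigma)=K(\tau)$,
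since $K(\sigma)=K(\tau)$ there. Hence
$\min_{[0,\tau]}\alpha_i\circ\gamma_k=-K(\tau)$, and so
$P_i\gamma_k=\gamma_{k-1}$. Finally,
$\varphi_i(\gamma_k)=h(R)-K(R)=c_k$.
\end{proof}

We can now prove Lemma~\ref{lem:braid}. Take $\gamma=\gamma_l$ from
Lemma~\ref{lem:prefix}. Applying \eqref{eq:concat} $l$ times, we
obtain, for every path~$\eta$,
\begin{align*}
P_{i_1}\cdots P_{i_l}(\gamma\cdot\eta)
&=(P_{i_1}\cdots P_{i_l}\gamma)\cdot(T_\ii^c\eta),\\
P_{j_1}\cdots P_{j_l}(\gamma\cdot\eta)
&=(P_{j_1}\cdots P_{j_l}\gamma)\cdot(T_\jj^{c'}\eta).
\end{align*}
Here the numbers
$c'_k=\varphi_{j_k}(P_{j_{k+1}}\cdots P_{j_l}\gamma)\in[0,\infty)$ do
not depend on~$\eta$. The left-hand sides agree by
Theorem~\ref{th:pitman}, so $T_\ii^c=T_\jj^{c'}$. Applying both
operators to $\eta_0$ and using Lemma~\ref{lem:monotone}(2), we find
that $\min_kc'_k=\min_kc_k>0$. \qed

\begin{thebibliography}{99}

\bibitem{BH} H.~Bao and X.~He, Product structure and regularity
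theorem for totally nonnegative flag varieties, \emph{Invent. Math.}
\textbf{237} (2024), 1--47.

\bibitem{BH2} H.~Bao and X.~He, Acyclic matchings on Bruhat intervals
and applications to total positivity, arXiv:2401.15933.

\bibitem{BBO1} P.~Biane, P.~Bougerol and N.~O'Connell, Littelmann
paths and Brownian paths, \emph{Duke Math. J.} \textbf{130} (2005),
127--167.

\bibitem{BBO2} P.~Biane, P.~Bougerol and N.~O'Connell, Continuous
crystal and Duistermaat--Heckman measure for Coxeter groups,
\emph{Adv. Math.} \textbf{221} (2009), 1522--1583.

\bibitem{Bj} A.~Bj\"orner, Posets, regular CW complexes and Bruhat
order, \emph{European J. Combin.} \textbf{5} (1984), 7--16.

\bibitem{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of
Coxeter groups}, Springer, 2005.

\bibitem{BW} A.~Bj\"orner and M.~Wachs, Bruhat order of Coxeter groups
and shellability, \emph{Adv. Math.} \textbf{43} (1982), 87--100.

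\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic
geometry}, Springer, 1998.

\bibitem{Ch} R.~Chhaibi, Littelmann path model for geometric crystals,
Whittaker functions on Lie groups and Brownian motion,
arXiv:1302.0902.

\bibitem{Co} M.~M.~Cohen, Simplicial structures and transverse
cellularity, \emph{Ann. of Math.} \textbf{85} (1967), 218--245.

\bibitem{Cs} M.~Coste, \emph{An introduction to o-minimal geometry},
Istituti Editoriali e Poligrafici Internazionali, Pisa, 2000.

\bibitem{CK} M.~Coste and K.~Kurdyka, On the link of a stratum in a
real algebraic set, \emph{Topology} \textbf{31} (1992), 323--336.

\bibitem{DHM} J.~F.~Davis, P.~Hersh and E.~Miller, Fibers of maps to
totally nonnegative spaces, arXiv:1903.01420.

\bibitem{FS} S.~Fomin and M.~Shapiro, Stratified spaces formed by
totally positive varieties, \emph{Michigan Math. J.} \textbf{48}
(2000), 253--270.

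\bibitem{FZ} S.~Fomin and A.~Zelevinsky, Double Bruhat cells and total
positivity, \emph{J. Amer. Math. Soc.} \textbf{12} (1999), 335--380.

\bibitem{GKL} P.~Galashin, S.~N.~Karp and T.~Lam, Regularity theorem
for totally nonnegative flag varieties, \emph{J. Amer. Math. Soc.}
\textbf{35} (2022), 513--579.

\bibitem{GG} Y.~Gao and T.~Gui, Lattice Bruhat intervals are
polytopal, arXiv:2610.17798.

\bibitem{He} P.~Hersh, Regular cell complexes in total positivity,
\emph{Invent. Math.} \textbf{197} (2014), 57--114.

\bibitem{KM} A.~Knutson and E.~Miller, Subword complexes in Coxeter
groups, \emph{Adv. Math.} \textbf{184} (2004), 161--176.

\bibitem{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties
and representation theory}, Birkh\"auser, 2002.

\bibitem{La} R.~C.~Lacher, Cell-like mappings.~I, \emph{Pacific J.
Math.} \textbf{30} (1969), 717--731.

\bibitem{Li} P.~Littelmann, A Littlewood--Richardson rule for
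symmetrizable Kac--Moody algebras, \emph{Invent. Math.} \textbf{116}
(1994), 329--346.

\bibitem{Lu} G.~Lusztig, Total positivity in reductive groups, in:
\emph{Lie theory and geometry}, Progr. Math. \textbf{123},
Birkh\"auser, 1994, 531--568.

\bibitem{Lu2} G.~Lusztig, Total positivity in reductive groups,~II,
arXiv:1904.07198.

\bibitem{Re} N.~Reading, The cd-index of Bruhat intervals,
\emph{Electron. J. Combin.} \textbf{11} (2004), \#R74.

\bibitem{RS} C.~P.~Rourke and B.~J.~Sanderson, \emph{Introduction to
piecewise-linear topology}, Springer, 1972.

\bibitem{SY} M.~Shiota and M.~Yokoi, Triangulations of subanalytic
sets and locally subanalytic manifolds, \emph{Trans. Amer. Math. Soc.}
\textbf{286} (1984), 727--750.

\end{thebibliography}

\end{document}
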